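# Optimal equidistribution by sequential interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Points are placed one at a time, each at a minimum of the potential created by its predecessors. On the interval, Kritzinger's sequence is proved to have discrepancy $O(n^{-1}\log n)$ and $L^2$ discrepancy $O(n^{-1}\sqrt{\log n})$, which settles the conjecture of Kritzinger and Steinerberger. Corresponding bounds are obtained for convex kernels on the circle. For the Green kernel of a closed surface, the empirical measure is proved to converge at the rate $n^{-1/2}$ in the Wasserstein distance, and the energy to be minimal up to $O(n)$. All these rates are optimal, and they hold for arbitrary starting points.

*Keywords:* sequential interaction, greedy sequence, discrepancy, kernel herding, Green energy.

## 1. Introduction

We consider particles that are placed one after another and never moved. Given a kernel $k$ and starting points $x_1,\dots,x_m$, the later points satisfy

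$$
x_{n+1}\in\operatorname*{argmin}_x\int k(x,y)\,\mu^n(dy),\qquad
\mu^{n+1}=\mu^n+\frac1{n+1}(\delta_{x_{n+1}}-\mu^n),
\tag{1.1}
$$

where $\mu^n$ is the empirical measure of $x_1,\dots,x_n$. On $[0,1]$, define the discrepancy function

$$
D_n(x)=\#\{i\le n:x_i\le x\}-nx .
$$

Kritzinger (2022) introduced a variant of (1.1) which makes the $L^2$ norm of $D_{n+1}$ as small as possible:

$$
x_{n+1}\in\operatorname*{argmin}_{y\in[0,1]}\int_0^1\big(D_n(x)+\mathbf 1_{\{y\le x\}}-x\big)^2dx .
\tag{1.2}
$$

A minimizer of the full $n$-particle energy has to be recomputed whenever $n$ changes. These rules instead produce a single infinite sequence. The question is whether that convenience costs any accuracy.

The rule (1.1) goes back to Leja (1957) in potential theory, and it is called kernel herding in machine learning (Chen et al., 2010). Computations have long shown errors far below those of random sampling. The usual proof of a fast rate for herding needs a condition that fails in infinite dimensions (Bach et al., 2012).

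In one dimension, Steinerberger (2020) and Brown and Steinerberger (2020) proposed that such rules give sequences of essentially optimal regularity. Pausinger (2021) confirmed this for strictly convex kernels on the circle and a single starting point, by identifying the result as a van der Corput sequence. For (1.2), Kritzinger (2022) proved $\|D_n\|_2=O(\sqrt n)$ and conjectured the optimal logarithmic bounds. Steinerberger (2024) took up the conjecture and obtained the order $n^{1/3}$, along a subsequence, for an integrated form of $D_n$. The experiments of Clément (2024) suggest that (1.2) even outperforms the best classical constructions.

For the Green kernel of a closed $d$-dimensional manifold, Brown and Steinerberger (2020) proved the optimal Wasserstein rate $n^{-1/d}$ when $d\ge3$. For $d=2$ their bound is $\sqrt{\log n/n}$, the rate of independent points, and the removal of the logarithm was left open. Bilyk et al. (2023) found the order of the second term of the greedy Riesz $s$-energy on $\mathbb S^d$ for $0<s<d$, a range that excludes the logarithmic energy. These are the best earlier results we know of.

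Theorem 2.1 proves the conjecture for (1.2), and Theorem 2.2 settles the problem on surfaces. The sequential setting resembles that of Du, Jiang and Li (2023). They let each particle of a diffusion system feel only its predecessors, and replace exchangeability by an inequality that is recursive in the particle index. Formally, (1.1) is the long-time, zero-noise form of their system with gradient drift and update rate $1/n$.

For the total energy, a recursion of this kind gives only the earlier bounds. We derive one instead for the potential of the first $s$ particles, measured in a domain from which the *later* particles have been cut out. On the line, the errors in this recursion telescope. On a surface, they are orthogonal in a Dirichlet form.

Two debts should be recorded. Andrievskii and Nazarov (2022) used a related descent through nested points to bound Lebesgue constants of real Leja sequences. Our passage from potentials to transport distances uses heat smoothing, as in Ambrosio et al. (2019) and Steinerberger (2021).

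**Example 1.1.** With no starting points and ties resolved to the left, (1.2) gives
$$
\tfrac12,\ \tfrac14,\ \tfrac56,\ \tfrac18,\ \tfrac7{10},\ \dots
$$
Theorem 2.1 yields $\|D_n\|_\infty\le5\lceil\log_2(2n+2)\rceil+1$ for this sequence.

Section 2 states the theorems, and Section 3 contains the auxiliary lemmas. The two theorems are proved in Sections 4 and 5.

Throughout, $\|\cdot\|_p$ is the $L^p$ norm for the uniform probability measure, and $v^\pm=\max(\pm v,0)$. We write $\mathcal W_2$ for the quadratic Wasserstein distance and identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$. Positive constants $c,C$ may change from line to line and never depend on $n$.

## 2. Main results

Whenever a minimizer is not unique, any minimizer may be chosen.

### 2.1. The interval and the circle

**Assumption 1** (convexity). The kernel on $\mathbb T$ is $k(x,y)=f(x-y)$, where $f$ is even, $1$-periodic and nonconstant, and its restriction to $[0,1]$ is convex and of class $C^2$.

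**Theorem 2.1.** *Let $m\ge0$, let $x_1,\dots,x_m$ be arbitrary, and let $n\ge\max(m,2)$ and $2\le p<\infty$.*

1. *If the later points obey (1.2), then*
$$
\|D_n\|_\infty\le(m+5)\lceil\log_2(2n+2)\rceil+1,\qquad
\|D_n\|_p\le C_p(m+1)\sqrt{\log n}.
$$
2. *If they obey (1.1) and Assumption 1 holds, then*
$$
\|D_n\|_\infty\le C_f(m+1)\log n,\qquad
\Big\|D_n-\int_0^1D_n\Big\|_p\le C_{f,p}(m+1)\sqrt{\log n}.
$$

*Remark 2.1.* None of these orders can be lowered. Every sequence has $\|D_n\|_\infty\ge c\log n$ for infinitely many $n$ (Schmidt, 1972). It also has $\|D_n-\int D_n\|_2\ge c\sqrt{\log n}$ for infinitely many $n$ (Proinov, 1986).

*Remark 2.2.* Take $f(x)=\frac12(x^2-x+\frac16)$ on $[0,1]$. Then (1.1) is herding in the periodic Sobolev space $H^1$, and its worst-case integration error is $n^{-1}\|D_n-\int D_n\|_2$. Herding therefore has error $O(n^{-1}\sqrt{\log n})$ in this infinite-dimensional space, from any start.

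*Remark 2.3.* The theorem does not cover the logarithmic kernel on $\mathbb T$, or the analogue of (1.2) on $[0,1]^d$ with $d\ge2$.

### 2.2. Closed surfaces

Let $M$ be a smooth, closed, connected Riemannian surface whose area measure $\sigma$ has mass one. Its Green function is defined by
$$
-\Delta G(\cdot,y)=\delta_y-1,\qquad \int G(\cdot,y)\,d\sigma=0 .
$$

**Theorem 2.2.** *Let $x_1,\dots,x_m\in M$ be distinct, $m\ge1$, and let the later points obey (1.1) with $k=G$. Then, for every $n\ge m$,*
$$
\mathcal W_2(\mu^n,\sigma)\le\frac C{\sqrt n},\qquad
\Big|\sum_{\substack{i,j\le n\\ i\ne j}}G(x_i,x_j)+\frac{n\log n}{4\pi}\Big|\le Cn ,
$$
*where $C$ depends only on $M$ and the starting points.*

*Remark 2.4.* Any $n$ points satisfy $\mathcal W_2(\mu^n,\sigma)\ge cn^{-1/2}$, since $n$ discs of radius $cn^{-1/2}$ cover at most half the area. Their energy is at least $-\frac1{4\pi}n\log n-Cn$ by a bound of Elkies, which also follows from (5.9) below. Hence every initial segment of the sequence has minimal energy up to $O(n)$.

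**Example 2.1** (logarithmic energy on the sphere). On the unit sphere $\mathbb S^2$, the rule chooses $x_{n+1}$ to maximize $\prod_{i\le n}|x-x_i|$. Theorem 2.2 gives
$$
\sum_{i\ne j}\log\frac1{|x_i-x_j|}=\Big(\frac12-\log2\Big)n^2-\frac12n\log n+O(n).
$$
Both displayed terms agree with those of the Fekete points.

## 3. Auxiliary lemmas

### 3.1. A recursive inequality on the line

Second derivatives are taken in the sense of distributions.

**Lemma 3.1.** *Let $u_m,\dots,u_n$ be continuous and $1$-periodic. Let $\nu_m,\dots,\nu_n$ be nonnegative $1$-periodic measures, each consisting of finitely many atoms per period, with*
$$
u_m''\ge-\nu_m,\qquad (u_s-u_{s-1})''\ge-\nu_s\quad(m<s\le n).
$$
*Suppose that $\nu_m$ has mass at most $\kappa_0$ per period. For $s>m$, suppose that $\nu_s$ has mass at most $\kappa$ per period, and that all its atoms are global minimizers of $u_{s-1}$. Then*
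$$
2u_n(x)-u_n(x+h)-u_n(x-h)\le(4\kappa+\kappa_0)h
\qquad(x\in\mathbb R,\ 0<h\le\tfrac12).
$$

*Proof.* For $J=(a,b)$, let $E_Ju$ be $u$ minus the affine function that agrees with $u$ at $a$ and $b$. For $x\in J$,
$$
E_Ju(x)=-\int_JG_J(x,y)\,u''(dy),\qquad
G_J(x,y)=\frac{(\min(x,y)-a)(b-\max(x,y))}{b-a}.
$$

By continuity, we may assume that $x$ is not an atom of any $\nu_s$. Remove the atoms of $\nu_{s+1},\dots,\nu_n$ from $(x-h,x+h)$, and let $J_s$ be the remaining component that contains $x$. Thus
$$
J_m\subset\dots\subset J_n=(x-h,x+h).
$$
Put $Q_s=E_{J_s}u_s(x)$.

Fix $s>m$ and let $w=E_{J_s}u_{s-1}$. Each endpoint of $J_{s-1}$ is either an endpoint of $J_s$ or a global minimizer of $u_{s-1}$ inside $J_s$. In both cases $w\le0$ there. Consequently
$$
w(x)\le E_{J_{s-1}}w(x)=Q_{s-1}.
$$
An atom $y$ of $\nu_s$ in $J_s$ lies outside $J_{s-1}$, so $G_{J_s}(x,y)\le|J_s|-|J_{s-1}|$. We obtain the recursion
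$$
Q_s\le w(x)+\int_{J_s}G_{J_s}(x,y)\,\nu_s(dy)
\le Q_{s-1}+\kappa\big(|J_s|-|J_{s-1}|\big).
\tag{3.1}
$$

Since $G_J\le|J|/4$, we have $Q_m\le\kappa_0h/2$. Summing (3.1) gives $Q_n\le2\kappa h+\kappa_0h/2$. The quantity to be bounded equals $2Q_n$. ∎

This estimate is one-sided. The next lemma shows that it controls the derivative from both sides.

**Lemma 3.2.** *Let $u$ be Lipschitz and $1$-periodic, with $u''\le B$ for some $B\ge2$. Suppose that*
$$
2u(x)-u(x+h)-u(x-h)\le Ah\qquad(x\in\mathbb R,\ 0<h\le\tfrac12).
$$
*Then, for $2\le p<\infty$,*
$$
\|u'\|_\infty\le\frac A2\lceil\log_2B\rceil+\frac12,\qquad
\|u'\|_p\le C_p(A+1)\sqrt{\log B}.
$$

*Proof.* Set $q_h(x)=(u(x+h)-u(x))/h$. The hypothesis at the point $x+h$ says that $q_h\le q_{2h}+A/2$. Since $q_1=0$, we get $q_{2^{-j}}\le Aj/2$. The same argument for $u(-\,\cdot)$ gives $q_{2^{-j}}\ge-Aj/2$. From $u''\le B$ we have, almost everywhere,
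$$
q_h(x)-\tfrac12Bh\le u'(x)\le q_h(x-h)+\tfrac12Bh .
$$
Taking $h=2^{-\lceil\log_2B\rceil}$ proves the first bound.

For the second, define
$$
d_h(x)=\frac{u(x+h)+u(x-h)-2u(x)}h,\qquad a_h=d_h+A\ge0 .
$$
For $h\le\frac12$, direct expansion gives
$$
\tfrac12a_h(x-h)+a_h(x)+\tfrac12a_h(x+h)=a_{2h}(x)+A .
$$
All terms on the left are nonnegative. Hence
$$
(1+2^{1-p})^{1/p}\|a_h\|_p\le\|a_{2h}\|_p+A .
$$
Iterating from $a_1=A$ shows that $\|d_{2^{-j}}\|_p\le C_pA$ for all $j\ge0$.

Let $x$ and $\theta$ be independent and uniform on $\mathbb T$. Let $I_j$ be the cell of the grid $\theta+2^{-j}\mathbb Z$ containing $x$, and let $Z_j$ be the average of $u'$ over $I_j$. Then $(Z_j)$ is a martingale with $Z_0=0$, and
$$
|Z_j-Z_{j-1}|=\tfrac12|d_{2^{-j}}(z_j)|,
$$
where the midpoint $z_j$ of $I_{j-1}$ is uniform on $\mathbb T$. The inequalities of Burkholder and Minkowski give $\|Z_j\|_p\le C_pA\sqrt j$.

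The measure $u''$ has mass zero and is at most $B$, so $|u''|(\mathbb T)\le2B$. Since $|u'(x)-Z_j|\le|u''|(I_j)$,
$$
\mathbb E|u'(x)-Z_j|^p\le(2B)^p2^{-j}.
$$
The choice $j=\lceil p\log_2(2B)\rceil$ finishes the proof. ∎

### 3.2. Potentials on a surface

Let $P_t=e^{t\Delta}$, with kernel $p_t$, and let $d=d(x,y)$ be the Riemannian distance. We use the standard heat kernel bounds on a closed surface (Li and Yau, 1986):
$$
\frac c{\min(t,1)}e^{-Cd^2/t}\le p_t(x,y)\le\frac C{\min(t,1)}e^{-cd^2/t}\qquad(t>0).
\tag{3.2}
$$
We also use $G=\int_0^\infty(p_t-1)\,dt$ and the expansion $p_t(x,x)=(4\pi t)^{-1}+O(1)$ for $t\le1$.

The resolvent $R_t=(1-t\Delta)^{-1}$ is a Markov operator with kernel $g_t/t$, where
$$
g_t(x,y)=\int_0^\infty e^{-\tau/t}p_\tau(x,y)\,d\tau .
$$
For $t\le1$, integration of (3.2) gives
$$
g_t\le C\log\Big(2+\frac{\sqrt t}d\Big)e^{-cd/\sqrt t},
\qquad
g_t\ge c\log\frac{2\sqrt t}d\quad\text{if }d\le\sqrt t .
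\tag{3.3}
$$

For the sequence of Theorem 2.2, define the potential and its screened version by
$$
U_n=\sum_{i\le n}G(\cdot,x_i),\qquad
F_{n,t}=U_n-R_tU_n=\sum_{i\le n}g_t(\cdot,x_i)-nt .
\tag{3.4}
$$
Both functions have mean zero.

**Lemma 3.3.** *There is $c_0\in(0,1)$ such that, for $n\ge m$ and $r=c_0n^{-1/2}$, the following hold.*

1. *The closed discs $\overline B(x_i,3r)$, $i\le n$, are disjoint, and $3r$ is smaller than the injectivity radius. Any disc of radius $\rho$ contains at most $C(1+n\rho^2)$ of these points.*
2. *For $m<s\le n$, we have $U_{s-1}\le\min U_{s-1}+C$ on $\overline B(x_s,r)$.*
3. *For $1/n\le t\le1$, $\lambda\ge1$ and $x\in M$,*
$$
\sum_{i\le n:\ d(x,x_i)\ge\lambda\sqrt t}g_t(x,x_i)\le Cnt\,e^{-c\lambda}.
$$
4. *For $t\le1$, we have $\|F_{n,t}\|_2\le C(\sqrt{nt}+nt)$.*

*Proof.* For $s\ge m$, the point $x_{s+1}$ minimizes $U_s$, so $F_{s,1/s}(x_{s+1})\le0$. Thus $g_{1/s}(x_{s+1},x_i)\le1$ for all $i\le s$. By (3.3), $d(x_{s+1},x_i)\ge cs^{-1/2}$. This separation and a comparison of areas prove (1).

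The function $v=U_{s-1}-\min U_{s-1}$ is nonnegative and vanishes at $x_s$. It solves $\Delta v=s-1$ in $B(x_s,2r)$. Harnack's inequality gives $v\le Cnr^2$ on $\overline B(x_s,r)$, which is (2).

Statement (3) follows from (1) and (3.3) by summing over annuli of width $\sqrt t$.

Finally, (1) and (3.2) give $\sum_jp_\tau(x_i,x_j)\le C(\tau^{-1}+n)$. Therefore
$$
\Big\|\sum_ig_t(\cdot,x_i)\Big\|_2^2
=\sum_{i,j}\int_0^\infty\tau e^{-\tau/t}p_\tau(x_i,x_j)\,d\tau
\le Cn(t+nt^2),
$$
and (4) follows. ∎

The last lemma plays the role of Lemma 3.2: bounds on positive parts suffice to control the gradient.

**Lemma 3.4.** *Let $0<\gamma<\frac12$. Let $U\in L^2(M)$ have mean zero, put $F_t=U-R_tU$, and assume that $\sup_{t\le1}t^{-\gamma}\|F_t\|_2<\infty$. If $\|F_t^+\|_2\le\Lambda t^\gamma$ for all $t\le1$, then*
$$
\|\nabla P_\tau U\|_2^2\le C_\gamma\Lambda^2\tau^{2\gamma-1}\qquad(\tau>0).
$$

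*Proof.* Put $a(t)=\|R_tF_t\|_2$ and $Y=\sup_{t\le1}t^{-\gamma}a(t)<\infty$. On the eigenspace of $-\Delta$ with eigenvalue $\lambda$, the map $U\mapsto R_tF_t$ multiplies by $t\lambda(1+t\lambda)^{-2}$. The spectral gap therefore gives $a(t)\le Ca(1)$ for $t\ge1$. Moreover, $t\,\partial_tF_t=R_tF_t$. It follows that
$$
a(t)+\|F_t\|_2\le C_\gamma Yt^\gamma\qquad(t>0).
\tag{3.5}
$$

For all sufficiently large $K$, (3.2) implies $p_t\le CKp_{Kt}$, with $C$ independent of $K$ and $t$. For $v\ge0$ this yields
$$
\|R_tv\|_2^2=\int_0^\infty\tau e^{-\tau}\langle v,P_{\tau t}v\rangle\,d\tau
\le CK\|R_{Kt}v\|_2^2 .
\tag{3.6}
$$
The resolvent identity $F_{Kt}=F_t+(K-1)R_{Kt}F_t$ gives
$$
0\le(K-1)R_{Kt}F_t^-\le|F_{Kt}|+F_t^++(K-1)R_{Kt}F_t^+ .
$$
Take norms and apply (3.6) to $v=F_t^-$. The result is
$$
a(t)\le CK^{-1/2}\|F_{Kt}\|_2+C\sqrt K\,\|F_t^+\|_2 .
$$
By (3.5), $Y\le C_\gamma K^{\gamma-1/2}Y+C\sqrt K\Lambda$. A large fixed $K$ gives $Y\le C_\gamma\Lambda$.

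Finally,
$$
\lambda e^{-2\tau\lambda}\le\frac{C\lambda}{(1+\tau\lambda)^3}
=3C\int_\tau^\infty\frac{\lambda^2\,dt}{(1+t\lambda)^4}.
$$
Hence $\|\nabla P_\tau U\|_2^2\le C\int_\tau^\infty a(t)^2t^{-2}\,dt$, and (3.5) concludes the proof. ∎

## 4. Proof of Theorem 2.1

We begin with (1.2). Expanding the square shows that, for $s\ge m$, the point $x_{s+1}$ minimizes
$$
\Phi_s(y)=\int_y^1\big(D_s(x)-x+\tfrac12\big)\,dx,\qquad y\in[0,1].
$$
Extend $\Phi_s$ to an even $2$-periodic function, and put $u_s(x)=\frac12\Phi_s(2x)$. On $\mathbb T$,
$$
u_s''=2(s+1)-\delta_0-\delta_{1/2}-\sum_{i\le s}\big(\delta_{x_i/2}+\delta_{-x_i/2}\big).
$$
For $s>m$, both points $\pm x_s/2$ minimize $u_{s-1}$. Lemma 3.1 therefore applies with $\kappa=2$ and $\kappa_0=2m+2$. We may then use Lemma 3.2 with $A=2m+10$ and $B=2n+2$. Part (1) follows from the identity
$$
D_n(y)=y-\tfrac12-u_n'(y/2)\qquad\text{for almost every }y\in[0,1].
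$$

Now let Assumption 1 hold. Multiplying $f$ by a positive constant, we may assume that $f'(1-)-f'(0+)=1$. Then $f''=\psi-\delta_0$ on $\mathbb T$, where $\psi$ is a continuous probability density.

The functions $u_s=\sum_{i\le s}f(\cdot-x_i)$ satisfy Lemma 3.1 with $\kappa=1$ and $\kappa_0=m$. Also $u_n''\le n\|\psi\|_\infty$. Lemma 3.2 gives
$$
\|u_n'\|_\infty\le C_f(m+1)\log n,\qquad
\|u_n'\|_p\le C_{f,p}(m+1)\sqrt{\log n}.
\tag{4.1}
$$

Let $v=D_n-\int D_n$, so that $v'=\sum_{i\le n}\delta_{x_i}-n$ on $\mathbb T$. Comparing derivatives and means, we find
$$
v-\psi*v=-u_n' .
$$
Since $\psi$ is positive on an interval, some convolution power of $\psi$ is bounded below by a positive constant. Convolution with that power is a strict contraction on mean-zero functions in every $L^q$, $1\le q\le\infty$. Hence
$$
v=-\sum_{j\ge0}\psi^{*j}*u_n',\qquad \|v\|_q\le C_f\|u_n'\|_q .
$$
Together with (4.1) and $\|D_n\|_\infty\le2\|v\|_\infty$, this proves part (2). ∎

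## 5. Proof of Theorem 2.2

In view of Lemma 3.4, the main task is to show that
$$
\|F_{n,t}^+\|_2\le C(nt)^{9/20}\qquad(0<t\le1).
\tag{5.1}
$$
When $nt$ is bounded, this follows from Lemma 3.3(4). We therefore fix $1/n\le t\le1$ and write
$$
N=nt,\qquad L=\log(2+N),\qquad B_s=\overline B(x_s,r),
$$
with $r$ as in Lemma 3.3.

**Step 1: the recursion.** Let $X$ be Brownian motion on $M$ with generator $\Delta$, and let $\zeta$ be an independent exponential time of mean $t$. Then $R_tv(x)=\mathbb E_xv(X_\zeta)$.

For $m\le s\le n$, let $H_s$ be the first time $X$ lies in $B_{s+1}\cup\dots\cup B_n$, with $H_n=\infty$. For $x\notin\{x_1,\dots,x_n\}$, define
$$
\tau_s=\min(H_s,\zeta),\qquad Q_s(x)=U_s(x)-\mathbb E_xU_s(X_{\tau_s}).
$$
In particular, $Q_n=F_{n,t}$.

For $m<s\le n$, set $h_s(x)=\mathbb P_x(\tau_{s-1}<\tau_s)$. This is the Lipschitz function on $M$ determined by
$$
h_s=1\ \text{on }B_s,\qquad h_s=0\ \text{on }\bigcup_{j>s}B_j,\qquad
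(t^{-1}-\Delta)h_s=0\ \text{elsewhere}.
\tag{5.2}
$$

Recall that $G-R_tG=g_t-t$. The strong Markov property and the lack of memory of $\zeta$ give, for $i\le s$,
$$
G(x,x_i)-\mathbb E_xG(X_{\tau_s},x_i)=g^{(s)}(x,x_i)-t\,\mathbb P_x(\zeta\le H_s),
$$
where
$$
g^{(s)}(x,y)=g_t(x,y)-\mathbb E_x\big[g_t(X_{H_s},y);\,H_s<\zeta\big]\le g_t(x,y).
$$
Thus $Q_m\le\sum_{i\le m}g_t(\cdot,x_i)$. For $s>m$,
$$
Q_s(x)-Q_{s-1}(x)\le g^{(s)}(x,x_s)
+\mathbb E_x\big[U_{s-1}(X_{\tau_{s-1}})-U_{s-1}(X_{\tau_s})\big].
$$

The difference inside the expectation vanishes unless $\tau_{s-1}<\tau_s$. On that event $X_{\tau_{s-1}}\in B_s$, so the difference is at most $C$ by Lemma 3.3(2). The expectation is therefore at most $Ch_s(x)$.

The function $g^{(s)}(\cdot,x_s)$ vanishes on the later discs and solves the equation in (5.2) outside $\bigcup_{j\ge s}B_j$. By (3.3), it is at most $CL$ on $\partial B_s$. The maximum principle bounds it by $CLh_s$ outside $B_s$. Inside $B_s$, (3.3) bounds it by $CL+C\log(r/d(\cdot,x_s))$. We have proved the counterpart of (3.1):
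$$
Q_s\le Q_{s-1}+CLh_s+C\mathbf 1_{B_s}\log\frac r{d(\cdot,x_s)} .
$$

The logarithmic terms have disjoint supports, and their sum has squared $L^2$ norm at most $Cnr^2\le C$. Also $\|Q_m^+\|_2\le C$. Summing over $s$ gives
$$
\|F_{n,t}^+\|_2\le CL\|S\|_2+C,\qquad S=\sum_{m<s\le n}h_s .
\tag{5.3}
$$

**Step 2: orthogonality.** Consider the inner product
$$
\mathcal E(u,v)=\int_M\big(\nabla u\cdot\nabla v+t^{-1}uv\big)\,d\sigma .
$$
By (5.2), $h_s$ is orthogonal to every Lipschitz function that vanishes on $\bigcup_{j\ge s}B_j$. Each $h_{s'}$ with $s'<s$ is such a function. Hence the $h_s$ are pairwise orthogonal.

For the same reason, $h_s$ has the least energy among functions with its values on those discs. Comparison with a cutoff supported in $B(x_s,2r)$ gives $\mathcal E(h_s,h_s)\le C(1+r^2/t)\le C$. For any set $I$ of indices, it follows that
$$
\Big\|\nabla\sum_{s\in I}h_s\Big\|_2^2+\frac1t\Big\|\sum_{s\in I}h_s\Big\|_2^2\le C|I| .
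\tag{5.4}
$$
Since $F_{n,t}$ has mean zero, (5.3) and (5.4) give a preliminary estimate, valid for all $n\ge m$ and $1/n\le t\le1$:
$$
\|F_{n,t}\|_1=2\|F_{n,t}^+\|_1\le C\sqrt{nt}\,\log(2+nt).
\tag{5.5}
$$

We also need a pointwise bound on $S$. Fix $x$, and let $\varphi(v)$ be the average of $v$ over $B(x,r)$. The squared norm of this functional with respect to $\mathcal E$ is the average of $g_t$ over $B(x,r)\times B(x,r)$, which is at most $CL$. Bessel's inequality gives $\sum_s\varphi(h_s)^2\le CL$.

Each $h_s$ is nonnegative and subharmonic outside $B_s$, and $B(x,r)$ meets at most one disc $B_s$. The mean value inequality gives $h_s(x)\le C\varphi(h_s)$ for all the other indices. Since $h_s\le1$, we conclude that $\sum_sh_s(x)^2\le CL$.

By (3.3) and the maximum principle, $h_s\le Cg_t(\cdot,x_s)$. Choose $C_1$ large. Lemma 3.3(3) shows that the points farther than $C_1L\sqrt t$ from $x$ contribute at most $C$ to $S(x)$. There are at most $CNL^2$ other points, so the Cauchy–Schwarz inequality gives
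$$
0\le S\le C\sqrt N\,L^{3/2}.
\tag{5.6}
$$

**Step 3: gaining a power of $N$.** We may assume that $N$ exceeds a large constant. Set
$$
q=\lfloor nN^{-1/8}\rfloor,\qquad t'=N^{3/4}/n,\qquad \ell=C_1L\sqrt{t'} .
$$
Since $n\ge N$, we have $n-q\ge\max(m,n/2)$, and $2\ell$ is smaller than the injectivity radius. Split $S=S_1+S_2$, where $S_2$ is the sum over the last $q$ indices. By (5.4),
$$
\|S_2\|_2^2\le Cqt\le CN^{7/8},\qquad \|\nabla S_1\|_2^2\le Cn .
\tag{5.7}
$$

The function $S_1$ vanishes on the last $q$ discs. We show that these discs come close to most points of $M$. Let $Z$ be the set of points at distance at least $\ell$ from all of $x_{n-q+1},\dots,x_n$. For large $C_1$, Lemma 3.3(3) gives, on $Z$,
$$
F_{n-q,t'}-F_{n,t'}=qt'-\sum_{n-q<i\le n}g_{t'}(\cdot,x_i)\ge qt'-1\ge cN^{5/8}.
$$
By (5.5), both functions on the left have $L^1$ norm at most $CN^{3/8}L$. Hence $\sigma(Z)\le CN^{-1/4}L$, and (5.6) yields
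$$
\int_ZS_1^2\,d\sigma\le CN^{3/4}L^4 .
$$

For the complement of $Z$, choose a maximal $\ell$-separated subset of the last $q$ points. The discs of radius $2\ell$ about these points cover $M\setminus Z$ with bounded overlap. In polar coordinates about each centre, $S_1$ vanishes for $\rho\le r$. Thus, for $\rho\le2\ell$,
$$
S_1(\rho,\theta)^2\le\log\frac{2\ell}r\int_r^{2\ell}|\partial_\rho S_1(u,\theta)|^2\,u\,du .
$$
Integrating over each disc and summing, we get
$$
\int_{M\setminus Z}S_1^2\,d\sigma\le C\ell^2L\,\|\nabla S_1\|_2^2\le CN^{3/4}L^3 .
$$
These two estimates, (5.7) and (5.3) give
$$
\|F_{n,t}^+\|_2\le CL\big(N^{7/16}+N^{3/8}L^2\big)\le CN^{9/20}.
$$
This proves (5.1).

**Step 4: transport distance and energy.** Apply Lemma 3.4 to $U_n$ with $\gamma=9/20$, $\Lambda=Cn^\gamma$ and $\tau=1/n$. Its finiteness assumption holds by Lemma 3.3(4). We obtain
$$
\|\nabla P_{1/n}U_n\|_2^2\le Cn .
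\tag{5.8}
$$

Let $\rho_n=n^{-1}\sum_{i\le n}p_{1/n}(\cdot,x_i)$. By (3.2), $\mathcal W_2(\mu^n,\rho_n\sigma)\le Cn^{-1/2}$. We use the following inequality of Peyre (2018): if $\rho$ is a probability density and $\rho-1=-\Delta v$, then $\mathcal W_2(\rho\sigma,\sigma)\le2\|\nabla v\|_2$. For $\rho=\rho_n$ we have $v=n^{-1}P_{1/n}U_n$. The first assertion of the theorem now follows from (5.8).

For the second assertion, put
$$
\Gamma=G-P_{2/n}G=\int_0^{2/n}(p_\tau-1)\,d\tau\ge-\frac2n .
$$
The spectral theorem gives $\|\nabla P_{1/n}U_n\|_2^2=\sum_{i,j}P_{2/n}G(x_i,x_j)$. Each diagonal term equals $\frac1{4\pi}\log n+O(1)$. Therefore
$$
\sum_{i\ne j}G(x_i,x_j)
=\|\nabla P_{1/n}U_n\|_2^2+\sum_{i\ne j}\Gamma(x_i,x_j)-\frac{n\log n}{4\pi}+O(n).
\tag{5.9}
$$
The sum involving $\Gamma$ is at least $-2n$. For each $j>m$, the minimality of $x_j$ gives
$$
\sum_{i<j}\Gamma(x_i,x_j)=\big(U_{j-1}-P_{2/n}U_{j-1}\big)(x_j)\le0 .
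$$
The pairs of starting points contribute at most $C$. By these bounds and (5.8), the first two terms on the right of (5.9) are $O(n)$. This proves the second assertion. ∎
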